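# Complete and proper minimal surfaces and pseudoholomorphic curves in arbitrary manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the approximate Riemann–Hilbert problem, with no exceptional set, for pseudoholomorphic curves in any almost complex manifold and for conformal minimal immersions in any Riemannian manifold. It follows that every Riemannian manifold of dimension at least three has the Calabi–Yau property: each compact bordered minimal surface is a uniform limit of complete ones with the same conformal structure and with Jordan boundary. In particular, a hemisphere of $S^3$ contains complete minimal surfaces, which answers a question of Choe. The same property holds for pseudoholomorphic curves. We also construct proper pseudoholomorphic discs through every point of an almost complex Stein domain of any dimension at least two.

## 1. Introduction

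We treat two settings together. All structures are smooth, and $M$ need not be complete or orientable.

**(R)** $M$ is a Riemannian manifold of dimension at least $3$. A *curve* is a conformal minimal immersion of a Riemann surface into $M$.

**(J)** $(M,J)$ is an almost complex manifold of complex dimension at least $2$, with a Hermitian metric. A *curve* is a $J$-holomorphic map of a Riemann surface into $M$.

Let $\Sigma$ be a compact connected Riemann surface with nonempty smooth boundary and interior $\Sigma^\circ$. A curve on $\Sigma$ is understood to be defined on a neighbourhood of $\Sigma$ in its double. A *disc* is a curve on $\overline{\mathbb D}$.

### Known results

Nadirashvili [16] constructed a complete bounded minimal disc in $\mathbb R^3$. Alarcón and Forstnerič [3] obtained every bordered conformal type by a Riemann–Hilbert method. With Drinovec Drnovšek and López they proved the Calabi–Yau property of $\mathbb R^n$ [1] and constructed proper minimal surfaces in minimally convex domains [2]. See [4] for the latest Euclidean results.

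The Calabi–Yau property is also known for holomorphic curves in complex manifolds and, through twistor spaces, for superminimal surfaces in self-dual Einstein four-manifolds (see [10, 11]). All these results rest on a holomorphic representation. Choe [7] asked whether an open hemisphere of $S^3$ contains a complete immersed minimal surface. Bessa and Pessoa [6] recently found obstructions under additional hypotheses.

Proper holomorphic curves were constructed by Forstnerič and Globevnik [12]. Drinovec Drnovšek and Forstnerič [9] needed only an exhaustion with two positive Levi eigenvalues. For nonintegrable $J$, Coupet, Sukhov and Tumanov [8] constructed proper discs in Stein domains of complex dimension two. They note that their proof works only in that dimension, and that a related result of Biolley in higher dimensions requires a subcritical exhaustion.

In higher dimensions, Bertrand and Kuzman [5, Theorem 5] state a Riemann–Hilbert theorem that requires special charts and leaves a small part of the boundary uncontrolled. This is enough for Poletsky's disc formula, but not for properness or completeness. Their paper motivated ours. We use none of its results. (The proof of its Lemma 6 bounds an $L^{2p}$ norm by an $L^p$ norm, which is not valid.)

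### New results

Theorems A, B and C hold in both settings.

**Theorem A (Calabi–Yau property).** *Every immersed curve $u:\Sigma\to M$ is a uniform limit of continuous maps $h:\Sigma\to M$ such that $h|_{\Sigma^\circ}$ is a complete immersed curve and $h|_{\partial\Sigma}$ is injective. If $\dim_{\mathbb R}M\ge5$, then $h$ can be chosen injective on $\Sigma$.*

A *frame* is an orthonormal pair $v=(v_1,v_2)$ of tangent vectors, with $v_2=Jv_1$ in case (J). For a function $\tau$, let $\mathcal L\tau(v)$ be the trace of $\operatorname{Hess}\tau$ on the span of $v$ in case (R), and the Levi form $-d(d\tau\circ J)(v_1,Jv_1)$ in case (J). Call $\tau$ *admissible* at a point if, in case (R), $\mathcal L\tau>0$ on all frames there, or, in case (J), the Levi form has at least two positive eigenvalues there.

**Theorem B (proper curves).** *Let $\varrho$ be an exhaustion function of $M$ that is admissible on $\{\varrho>c\}$. Let $u:\Sigma\to M$ be an immersed curve with $\varrho\circ u>c$ on $\partial\Sigma$, and let $S\subset\Sigma^\circ$ be finite. Then $u$ can be approximated on compact subsets of $\Sigma^\circ$ by proper complete immersed curves $\Sigma^\circ\to M$ with the same $1$-jets as $u$ on $S$.*

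**Corollary.**

1. *Every nonempty open subset of $M$ contains a relatively compact complete immersed curve with the conformal type of $\Sigma^\circ$. In particular, Choe's question has a positive answer.*
2. *$\Sigma^\circ$ admits a proper conformal minimal immersion into every Cartan–Hadamard manifold of dimension at least $3$.*
3. *In case (J), let $\varrho$ be a strictly plurisubharmonic exhaustion, $c$ a regular value and $\Omega=\{\varrho<c\}$. Through every point of $\Omega$, in every direction, there is a proper $J$-holomorphic immersion $\mathbb D\to\Omega$ that extends continuously to $\overline{\mathbb D}$.*

Part 3 removes the dimension restriction of [8]. We claim no boundary regularity beyond continuity.

A *family of discs along $u$* is a smooth map $G:\partial\Sigma\times\overline{\mathbb D}\to M$ such that each $G(x,\cdot)$ is a disc with $G(x,0)=u(x)$. It is *transverse* if $u$ and all the discs are immersions, and the tangent planes of $u$ at $x$ and of $G(x,\cdot)$ at $0$ are distinct in case (J), or meet in exactly a line in case (R). Put $m(G)=\min|\partial G(x,\omega)/\partial\operatorname{Re}\omega|$. Write $\operatorname{dist}_u$ for the distance that $u$ induces on $\Sigma$.

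**Theorem C (Riemann–Hilbert problem).** *Let $G$ be a family of discs along a curve $u:\Sigma\to M$, assumed transverse in case (R). Let $\varepsilon>0$ and $x_0\in\Sigma^\circ$, and let $S\subset\Sigma^\circ$ be finite. For every sufficiently thin collar $U$ of $\partial\Sigma$, with projection $\operatorname{pr}:U\to\partial\Sigma$, there is a curve $h:\Sigma\to M$ such that:*

1. *$\operatorname{dist}(h(x),G(x,\partial\mathbb D))<\varepsilon$ for every $x\in\partial\Sigma$;*
2. *$\operatorname{dist}(h(x),G(\operatorname{pr}x,\overline{\mathbb D}))<\varepsilon$ for every $x\in U$;*
3. *$h$ is $\varepsilon$-close to $u$ in $C^1(\Sigma\setminus U)$ and has the same $1$-jets on $S$;*
4. *if $G$ is transverse, then $h$ is an immersion and*
$$\operatorname{dist}_h(x_0,\partial\Sigma)\ge\operatorname{dist}_u(x_0,\partial\Sigma)+m(G)-\varepsilon .$$

We start from the classical approximate solution $G(z,z^N)$, modified in case (R) by the spinor cross term of [3]. Its derivatives blow up with $N$. The new point is that weighted $L^2$ estimates of Carleman–Hörmander type [14] still invert the linearized equation. The passage from Theorem C to Theorems A and B follows the strategy of [1, 9, 12, 16].

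We embed $M$ isometrically in some $\mathbb R^d$ and write $\pi$ for the nearest-point retraction of a tubular neighbourhood onto $M$.

## 2. A correction lemma

Near each boundary circle choose a conformal coordinate $z=\theta+it$, with $\theta\in\mathbb R/2\pi\mathbb Z$, in which $\Sigma=\{t\ge0\}$. The collars in Theorem C are the sets $U=\{0\le t<t_1\}$. Fix a conformal metric $g_1$ equal to $|dz|^2$ near $\partial\Sigma$. For a large integer $N$ put
$$g_N=N^2g_1,\qquad \zeta=Nz,\qquad y=Nt,\qquad \Sigma^\sigma=\Sigma\cup\{-\sigma\le y\le0\}.$$

**In Sections 2–4, derivatives, norms and integrals on $\Sigma^\sigma$ refer to $g_N$, and constants are independent of $N$.** An object is *uniformly smooth* if each of its derivatives is bounded independently of $N$, in suitable coordinates and orthonormal frames over unit discs. The transition maps are required to satisfy the same bounds.

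Solve $\Delta_{g_1}\rho=-1$ on $\Sigma$ with $\rho|_{\partial\Sigma}=0$, extend $\rho$ smoothly, and set
$$R=1+N\rho .$$
Fix $\sigma>0$ so small that $R\ge\frac12$ on $\Sigma^\sigma$. By Hopf's lemma, $R\asymp1+|y|$ near $\partial\Sigma$. We have $|\nabla R|\le C$ and $R\le CN$, so the Gauss curvature of $g_N$ is $O(R^{-2})$. Moreover, for some $c_0>0$,
$$-R^2\Delta\log R=|d\rho|_{g_1}^2-(\rho+N^{-1})\Delta_{g_1}\rho\ge c_0 .$$

Let $x_i$ range over the boundary points with $\theta\in 2\pi\mathbb Z/N$. Fix a smooth embedding $\iota$ of the double in a Euclidean space, and put $R_i=(1+N^2|\iota-\iota(x_i)|^2)^{1/2}$. Then
$$R\asymp\min_iR_i,\qquad \sum_iR_i^{-2}\le C,\qquad \int R_i^{-4}\le C,\qquad |\Delta\log R_i|\le CR^{-2}. \tag{1}$$
The weights $W_i=R^{-2b}R_i^{-4}$ therefore satisfy
$$\Delta\log W_i\ge(2c_0b-C)R^{-2}, \tag{2}$$
with $C$ independent of $b$ and $i$.

**Lemma 1.** *Fix $b\ge6$. For each large $N$ let*
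$$\mathcal F(v)=e+Lv+L'v+Q(v)$$
*be a differential operator of order $k\in\{1,2\}$ between Euclidean vector bundles over $\Sigma^\sigma$. Let $\delta=\delta_N>0$ and $\Lambda=\Lambda_N\ge1$ satisfy $\delta\Lambda^2\to0$. Assume:*

*(a) $L$ is linear, uniformly smooth and uniformly elliptic. $Q$ is a uniformly smooth function of the point and of the $k$-jet of $v$, for jets in a fixed neighbourhood of zero, and it vanishes to second order at the zero jet.*

*(b) $L'$ is linear. Its coefficients, the section $e$, and each of their derivatives are $O(\delta R^{-b-6})$.*

*(c) For all $i$ and all smooth $\phi$ compactly supported in the interior of $\Sigma^\sigma$,*
$$\int W_iR^{-4}|\phi|^2\le C\Lambda^2\int W_i|L^*\phi|^2 .$$

*Then for large $N$ the equation $\mathcal F(v)=0$ has a smooth solution on $\Sigma^{\sigma/2}$ such that $v$ and each of its derivatives are $O(\delta\Lambda R^{-b})$.*

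*Proof.* Let $\Omega=\Sigma^{3\sigma/4}$ and
$$\|v\|_{l,a}=\sup_{x\in\Omega}R(x)^a\|v\|_{C^{l,1/2}(B(x,1)\cap\Omega)} .$$
We first construct a right inverse of $L$. Given $f$ on $\Omega$, extend it to $\Sigma^\sigma$ by reflection. Partition $\Sigma^\sigma$ into measurable sets $V_i$ on which $R_i=\min_jR_j$.

By (c) and the Riesz representation theorem, the equation $Lv_i=f1_{V_i}$ has a weak solution with
$$\|R^bR_i^2v_i\|_{L^2}\le C\Lambda\|R^{b+2}R_i^2f\|_{L^2(V_i)}\le C\Lambda\|f\|_{0,b+6}.$$
The last step uses $R\asymp R_i$ on $V_i$ and (1). We take the solution of least weighted norm, which is linear in $f$. Set $Tf=\sum_iv_i$. Then $LTf=f$, and
$$\|Tf\|_{L^2(B(x,2))}\le C\Lambda\|f\|_{0,b+6}\,R(x)^{-b}\sum_iR_i(x)^{-2}.$$
By (1) and interior Schauder estimates, $\|Tf\|_{k,b}\le C\Lambda\|f\|_{0,b+6}$.

Since $2b\ge b+6$, assumption (a) gives
$$\|Q(v)-Q(v')\|_{0,b+6}\le C(\|v\|_{k,b}+\|v'\|_{k,b})\|v-v'\|_{k,b}$$
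for small $v,v'$. Hence, for a suitable $C_1$, the map $f\mapsto-e-L'Tf-Q(Tf)$ sends the ball $\|f\|_{0,b+6}\le C_1\delta$ into itself, with Lipschitz constant $O(\delta\Lambda^2)$. Its fixed point gives a solution $v=Tf$.

Interior elliptic regularity shows that $v$ is uniformly smooth on $\Sigma^{2\sigma/3}$. Schauder estimates for the linear equation $\big(\int_0^1D\mathcal F(sv)\,ds\big)v=-e$ then give the weighted bounds on all derivatives. ∎

We verify (c) by means of two standard inequalities. Let $\phi$ be a compactly supported section of a Hermitian bundle with a unitary connection of curvature $\Theta$, and let $W>0$ be smooth. Then
$$\int W|(\nabla_1\pm i\nabla_2)\phi|^2\ge\int W(\Delta\log W-C|\Theta|)|\phi|^2, \tag{3}$$
$$\int W|\nabla\phi|^2\ge\int W(\Delta\log W)|\phi|^2 . \tag{4}$$
The subscripts refer to an oriented orthonormal basis.

Inequality (3) is the Bochner–Kodaira inequality. In a flat coordinate, the operator $D=\nabla_1\pm i\nabla_2$ and its adjoint $D^\dagger$ in $L^2(W)$ satisfy $D^\dagger D-DD^\dagger=\Delta\log W\mp2i\Theta_{12}$. Inequality (4) follows by expanding $\int W|\nabla\phi+d\log W\otimes\phi|^2\ge0$ and integrating by parts.

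## 3. The pseudoholomorphic case

We begin the proof of Theorem C. In both settings, replace $G(x,\omega)$ by $G(x,r\omega)$ with $r<1$ close to $1$, and decrease $\sigma$. The discs are then defined for $|\omega|\le e^{2\sigma}$.

Take $t_1$ small. Let $\chi(t)\in[0,1]$ be a cutoff equal to $1$ for $t\le t_1/2$ and to $0$ for $t\ge t_1$. Put
$$w=\chi(t)e^{iNz},$$
extended by zero. The function $w$ and its derivatives are $O(e^{-y})$, hence $O(R^{-m})$ for every $m$.

In case (J) define
$$\Phi(z,\omega)=\pi\big(G(\theta,\omega)+u(z)-u(\theta)\big).$$
Put $\varphi(z)=\Phi(z,w)$ for $t<t_1$, and $\varphi=u$ elsewhere. The map $\varphi$ is uniformly smooth, and $|d\varphi|\le C/R$.

The antilinear part of $d_z\Phi$ vanishes when $\omega=0$, and that of $d_\omega\Phi$ vanishes when $t=0$. Therefore $\bar\partial_J\varphi$ and its derivatives are
$$O\big((N^{-1}+|t|)e^{-y}\big)=O(N^{-1}R^{-m})\quad\text{for every }m .$$

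Choose a connection on $TM$ that preserves $J$ and the metric. For sections $v$ of $\varphi^*TM$ put
$$\mathcal F(v)=\mathcal P_v^{-1}\bar\partial_J(\exp_\varphi v),$$
where $\mathcal P_v$ is parallel transport along the geodesics $\exp_\varphi(sv)$. The linearization at zero is $L=\nabla^{0,1}+B$. Here $B$ is a real-linear torsion term of order zero, and $|B|\le C|d\varphi|\le C/R$. The curvature of $\varphi^*TM$ is $O(|d\varphi|^2)=O(R^{-2})$. Thus (2) and (3) give
$$\int W_i|L^*\phi|^2\ge(c\,b-C)\int W_iR^{-2}|\phi|^2, \tag{5}$$
with $c>0$ and $C$ independent of $b$.

For every sufficiently large $b$, Lemma 1 now applies with $\delta=N^{-1}$, $\Lambda=1$ and $L'=0$. It gives a curve $h$ on $\Sigma$ with
$$|h-\varphi|+|dh-d\varphi|\le CN^{-1}R^{-b}. \tag{6}$$

Suppose that $G$ is transverse. Then $|d\varphi(\xi)|\ge c(N^{-1}+|w|)|\xi|$ for all tangent vectors $\xi$. Where $t$ and $|w|$ are both small, this holds because the two tangent planes meet only at zero. Where $|w|$ is bounded below, the derivative in $\omega$ dominates. Where $t$ is bounded below, the derivative of $u$ dominates.

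Finally, $N^{-1}R^{-b}=o(N^{-1}+|w|)$ uniformly, as one sees by separating the region $y\le\frac12\log N$ from its complement. So $h$ is an immersion.

## 4. The minimal case

### 4.1. The approximate solution

Put $e_0=u_z(\theta)$ and $e_2=2iG_\omega(\theta,0)$. By transversality these are independent null vectors in the complexification of a three-dimensional subspace of $T_{u(\theta)}M$.

In an orthonormal basis of that subspace, the null vectors are the values of
$$q(a',a'')=(a'^2-a''^2,\ i(a'^2+a''^2),\ 2a'a''),$$
and $|q(a)|=\sqrt2\,|a|^2$. Write $e_0=q(a_0)$ and $e_2=q(a_1)$, with $a_0,a_1\in\mathbb C^2$ independent. Define $e_1$ by
$$X(\theta,\gamma):=q(a_0+\gamma a_1)=e_0+\gamma e_1+\gamma^2e_2,\qquad\gamma\in\mathbb C .$$

The vector $e_1$ is determined up to sign. If its sign changes on going around a boundary circle, replace $G(\theta,\omega)$ on that circle by $G(\theta,e^{i\theta}\omega)$. This multiplies $e_1$ by $e^{i\theta/2}$ and does not affect the conclusions of Theorem C. So we may assume that $e_1$ is smooth on $\partial\Sigma$.

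Define
$$\Phi(z,\omega,\eta)=\pi\big(G(\theta,\omega)+u(z)-u(\theta)+2\operatorname{Im}(\eta\, e_1(\theta))\big).$$
Put $\varphi(z)=\Phi(z,w^2,N^{-1/2}w)$ for $t<t_1$, and $\varphi=u$ elsewhere. From now on $\gamma=N^{1/2}w$. Where $\chi=1$ we have
$$\varphi_\zeta=N^{-1}\big(\Phi_z+i\gamma\Phi_\eta+2i\gamma^2\Phi_\omega\big). \tag{7}$$
If the derivatives of $\Phi$ are evaluated at $(\theta,0,0)$, the bracket becomes $X(\theta,\gamma)$.

Introduce the functions
$$\ell=N^{-1}+|w|^2,\qquad \lambda=\frac{|X|}{|e_0|}=1+2\operatorname{Re}(\alpha\gamma)+\beta|\gamma|^2,\qquad p=\frac{8(\beta-|\alpha|^2)|\gamma|^2}{\lambda^2}.$$
Here $\alpha$ and $\beta$ are smooth functions of $\theta$, with $\beta>|\alpha|^2$ because $a_0$ and $a_1$ are independent. Where $w=0$ we take $\lambda=1$ and $p=0$. Note that $\lambda\asymp N\ell$ and $\ell\le C/R$.

If $\alpha,\beta$ are constant and $\chi=1$, then $\Delta=4|\gamma|^2\partial_\gamma\partial_{\bar\gamma}$ gives $\Delta\log\lambda^2=p$. Derivatives of $\alpha$ and $\beta$ contribute $O(N^{-1}|\gamma|+N^{-2})=O(R^{-2})$. The cutoff contributes terms exponentially small in $N$. Hence
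$$\Delta\log\lambda^2=p+O(R^{-2}),\qquad\text{and}\qquad \Delta\log p=-p+O(R^{-2})\ \text{ for }t\le t_1/2. \tag{8}$$

Call a quantity *negligible* if it and each of its derivatives are $O(N^{-1/5}R^{-m})$ for every $m$.

**Lemma 2.** *For large $N$, $\varphi$ is an immersion. Write its induced metric as $\mu^2\hat g$, where $\hat g$ has the same area form as $g_N$. Let $A$ be its second fundamental form in $M$, and let $H=\operatorname{tr}A$. Then:*

- *$\mu\asymp\ell$, and $\hat g-g_N$ and $\ell H$ are negligible;*
- *$\mu^2|A|^2\le p+CR^{-2}$, where $|A|$ is taken in the induced metric;*
- *the curvature of the normal bundle is $O(R^{-2})$.*

*On a unit disc centred at $z_0$, after the target is dilated by $\ell(z_0)^{-1}$, the map $\varphi$ is uniformly smooth and uniformly immersive.*

*Proof.* Put $\ell_0=\ell(z_0)$. In the collar let $\theta_0$ and $y_0$ be the values of $\theta$ and $y$ at $z_0$. On the unit disc we compare $\varphi$ with an exact conformal minimal immersion $Y$. In each case below, $\ell_0^{-1}dY$ is uniformly smooth and bounded below, and the estimates hold with all derivatives.

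*Case I: $y_0\le\frac14\log N$.* Take $Y=G(\theta_0,w^2)=\Phi(\theta_0,w^2,0)$. Then
$$\varphi-Y=O(N^{-1}\log N+N^{-1/2}|w|)=O(N^{-1/4}\ell_0).$$

*Case II: $\frac14\log N\le y_0\le\frac34\log N$.* Define $Y$ by $Y_\zeta=N^{-1}X(\theta_0,\gamma)$ and $Y(z_0)=\varphi(z_0)$. This is a conformal minimal immersion into a three-dimensional affine subspace of $\mathbb R^d$. The arguments of $\Phi$ in (7) differ from $(\theta_0,0,0)$ by $O(N^{-1/2})$. Hence $\varphi-Y=O(N^{-1/2}\ell_0)$.

*Case III: all remaining points.* Take $Y=u$. Outside the collar $\varphi=Y$. Inside it,
$$\varphi-Y=O(N^{-1/2}e^{-y})=O(N^{-1/5}e^{-y/15}\ell_0).$$

In all three cases $\ell_0^{-1}(\varphi-Y)$ is negligible; in Cases I and II we use $R=O(\log N)$. Now dilate the target by $\ell_0^{-1}$.

In Cases I and III, $Y$ is minimal in $M$. Its second fundamental form is bounded before dilation, so it is $O(\ell_0)$ afterwards. The dilated ambient curvature is $O(\ell_0^2)$. The assertions follow from the Ricci equation and $\ell_0\le C/R$.

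In Case II, the dilated manifold $M\subset\mathbb R^d$ has second fundamental form $O(\ell_0)=O(N^{-1/2})$, which is negligible. The surface $Y$ has flat normal bundle, since it lies in a three-space. Its conformal factor is a constant multiple of $\lambda(\theta_0,\gamma)$. By the Gauss equation it satisfies $\mu_Y^2|A_Y|^2=\Delta\log\mu_Y^2=p$ at $z_0$. The assertions follow again. ∎

### 4.2. The Jacobi operator

For a normal field $v$ let $\varphi^v=\exp_\varphi(\ell v)$, and define
$$\mathcal F(v)=\ell^{-1}\mu^2\big(\mathcal P^{-1}H(\varphi^v)\big)^\perp .$$
Here $\mathcal P$ is parallel transport from $\varphi$ to $\varphi^v$, and $\perp$ is projection onto the normal bundle of $\varphi$. If $v$ is $C^1$-small and $\mathcal F(v)=0$, then $\varphi^v$ is a minimal immersion.

The dilated target metrics have uniformly bounded geometry near the image of $\varphi$. So Lemma 2 shows that $\mathcal F$ is uniformly smooth and that $\mathcal F(0)$ is negligible.

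The linearization of mean curvature is the Jacobi operator. By conformal invariance of the Laplacian,
$$D\mathcal F(0)=L+L',\qquad L=\ell^{-1}L_0\,\ell,\qquad L_0=\Delta^\perp+\mathcal A+\mathcal R .$$
Here $\Delta^\perp$ is the normal Laplacian for $g_N$. The operator $L'$ accounts for $\hat g-g_N$ and has negligible coefficients. The symmetric endomorphism $\mathcal A\nu=\mu^2\sum\langle\nu,A_{jk}\rangle A_{jk}$ is nonnegative, with trace $\mu^2|A|^2$. The symmetric ambient curvature term $\mathcal R$ is $O(\ell^2)$. By Lemma 2 we can write
$$\mathcal A+\mathcal R=P+O(R^{-2}),\qquad P\text{ symmetric},\quad 0\le P\le p . \tag{9}$$

The function $p$ has size one near $y=\frac12\log N$, where $R^{-2}$ is small. So the weight $W_i$ cannot absorb $P$. We absorb it with a power of $\lambda$.

**Lemma 3.** *Let $\kappa=1/20$ and $W=W_i\lambda^{2+2\kappa}$. If $b$ is large, and then $N$ is large, every compactly supported normal field $\nu$ satisfies*
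$$\int WR^{-4}|\nu|^2\le C\int W|L_0\nu|^2 .$$

*Proof.* Norms are taken in $L^2(W)$, and the constants $C$ below do not depend on $b$. By (2) and (8),
$$\Delta\log W\ge(1+\kappa)p+(2c_0b-C)R^{-2}. \tag{10}$$
Apply (3) to the $(1,0)$-part of $\nabla\nu$. Since $\nu$ is real, $|(\nabla_1-i\nabla_2)\nu|=|\nabla\nu|$. The second derivative $(\nabla_1+i\nabla_2)(\nabla_1-i\nabla_2)\nu$ has real part $\Delta^\perp\nu$, and its imaginary part is a curvature term of size $O(R^{-2}|\nu|)$. For large $b$ we obtain
$$\int Wp|\nabla\nu|^2+c_0b\|R^{-1}\nabla\nu\|^2\le\|\Delta^\perp\nu\|^2+C\|R^{-2}\nu\|^2. \tag{11}$$

For $t\le t_1/2$, (8) and (10) give $\Delta(Wp)\ge Wp\,\Delta\log(Wp)\ge\kappa Wp^2$. Elsewhere $p$ and its derivatives are exponentially small in $N$. Thus for large $N$,
$$\Delta(Wp)\ge\kappa Wp^2-WR^{-4}\quad\text{everywhere}.$$
Put $f=\Delta^\perp\nu+P\nu$. Integrate by parts and use $p\langle P\nu,\nu\rangle\ge|P\nu|^2$:
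$$\begin{aligned}\int Wp|\nabla\nu|^2&=\tfrac12\int\Delta(Wp)|\nu|^2-\int Wp\langle\nu,\Delta^\perp\nu\rangle\\&\ge\tfrac\kappa2\|p\nu\|^2-\tfrac12\|R^{-2}\nu\|^2+\|P\nu\|^2-\|f\|\,\|p\nu\| .\end{aligned}$$
On the other hand,
$$\|\Delta^\perp\nu\|^2\le\|f\|^2+2\|f\|\,\|p\nu\|+\|P\nu\|^2.$$
Insert both estimates in (11). The terms $\|P\nu\|^2$ cancel, leaving
$$c_0b\|R^{-1}\nabla\nu\|^2+\tfrac\kappa2\|p\nu\|^2\le\|f\|^2+3\|f\|\,\|p\nu\|+C\|R^{-2}\nu\|^2 .$$
Young's inequality and (9) now give
$$c_0b\|R^{-1}\nabla\nu\|^2\le C\|L_0\nu\|^2+C\|R^{-2}\nu\|^2 .$$
Finally, (4) with the weight $WR^{-2}$ gives $\|R^{-1}\nabla\nu\|^2\ge c_0b\|R^{-2}\nu\|^2$. For large $b$ the last term on the right is absorbed. ∎

We have $L^*=\ell L_0\ell^{-1}$, $\lambda\asymp N\ell$ and $c\le\lambda\le CN$. So Lemma 3, applied to $\nu=\phi/\ell$, gives condition (c) of Lemma 1 with $\Lambda=N^{1/20}$. With $\delta=N^{-1/5}$ we have $\delta\Lambda^2=N^{-1/10}\to0$.

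Lemma 1 therefore yields a minimal immersion $\psi=\varphi^v$ of $\Sigma^{\sigma/2}$, where $v$ and its derivatives are $O(N^{-3/20}R^{-b})$.

### 4.3. Restoring the conformal structure

Let $j$ be the complex structure of $\Sigma$, and let $j'$ be the one induced by $\psi$. Then $j'-j$ and its derivatives are $O(N^{-3/20}R^{-b})$. On $\Sigma^{\sigma/4}$ we seek a map $f=\exp^{g_N}\xi$, with $\xi$ a small vector field, such that
$$\tfrac12\big(df+j'(f)\,df\,j\big)=0 .$$
Transport the left side back to the base point and take its $j$-antilinear part. Since $j'$ is close to $j$, this gives an equivalent equation. It has the form
$$e+\bar\partial\xi+L'\xi+Q(\xi)=0,$$
where $e$ and the coefficients of $L'$ satisfy the same bounds as $j'-j$.

By (2) and (3), the estimate (5) holds for $L=\bar\partial$. So for large $b$, Lemma 1 applies with exponent $b-6$, $\delta=N^{-3/20}$ and $\Lambda=1$. The composition $h=\psi\circ f$ is a conformal minimal immersion of $\Sigma^{\sigma/8}$, and
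$$|h-\varphi|+|dh-d\varphi|\le CN^{-3/20}\,\ell\,R^{6-b}. \tag{12}$$

## 5. Deformations and the end of the proof of Theorem C

Let $\mathcal J_x$ be the manifold of $1$-jets at $x$ that are complex linear in case (J), or conformal and injective in case (R).

**Lemma 4.** *A curve $u$ on $\Sigma$ belongs to a family of curves $u_s$, with $u_0=u$ and $s$ near zero in a Banach space, that is smooth on finite-dimensional subspaces and has the following property. For every finite $S\subset\Sigma$, the map*
$$s\mapsto(j^1_xu_s)_{x\in S}\in\prod_{x\in S}\mathcal J_x,$$
*restricted to a suitable finite-dimensional subspace, is a submersion at zero.*

*Proof.* Let $E$ be the linearized Cauchy–Riemann operator, or the Jacobi operator, of $u$ on a connected noncompact neighbourhood $\Sigma'$ of $\Sigma$. It is elliptic, and $E^*$ has the unique continuation property by the theorems of Carleman and Aronszajn.

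Elliptic estimates and compactness then give $\|\phi\|_{L^2}\le C\|E^*\phi\|_{L^2}$ for $\phi$ supported in a fixed compact set. By duality and Schauder estimates, $E$ has a bounded right inverse in Hölder spaces on a compact neighbourhood of $\Sigma$. The implicit function theorem parametrizes the nearby $J$-holomorphic maps, or the nearby minimal normal graphs, by $\ker E$.

Every $1$-jet compatible with the equation $Ev=0$ is the jet of a local solution. The Lax–Malgrange theorem [15] says that, when $E^*$ has unique continuation, solutions on an open set whose complement in $\Sigma'$ has no compact component are locally smooth limits of solutions on $\Sigma'$. Apply it to disjoint small discs around the points of $S$. The jets on $S$ of elements of $\ker E$ form a dense linear subspace of the finite-dimensional space of compatible jets, hence all of it. This proves case (J).

In case (R) we obtain minimal immersions whose normal variations have arbitrary $1$-jets on $S$. Apply the argument for case (J), with parameters, to maps from a smaller neighbourhood of $\Sigma$ into these surfaces with their induced complex structures. This makes the immersions conformal and adds tangential variations with arbitrary holomorphic $1$-jets on $S$. The two kinds of variations span the tangent space of $\prod\mathcal J_x$. ∎

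**General position.** Lemma 4, compactness and Sard's theorem give two ways to approximate an immersed curve in $C^1(\Sigma)$.

- **(G1)** By curves injective on $\partial\Sigma$, or on $\Sigma$ if $\dim_{\mathbb R}M\ge5$. Nearby immersions are uniformly locally injective, so only a compact set of pairs $x\ne x'$ matters. Choose a finite-dimensional family for which $s\mapsto(u_s(x),u_s(x'))$ is submersive at all these pairs.
- **(G2)** By curves that have the same $1$-jets on a given finite $S\subset\Sigma^\circ$ and whose boundary avoids a given submanifold of codimension at least two. Apply Lemma 4 to the sets $S\cup\{x\}$ with $x\in\partial\Sigma$, and restrict to the parameters that fix the jets on $S$.

**Interpolation.** Choose a finite-dimensional family $u_s$ for which the jet map on $S$ is a local diffeomorphism. For $|s|\le N^{-2}$, repeat Section 3 or 4 with $u_s(z)$ in place of $u(z)$, keeping $u(\theta)$, $G$ and $e_1$ unchanged.

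All estimates hold uniformly in $s$. In Section 3 the additional error is $O(N^{-2}e^{-y})$. In Cases I and II of Lemma 2 the additional relative error is $O(N^{-1})$. In Case III we compare with $u_s$.

The resulting curves $h_s$ can be chosen continuous in $s$. Indeed, identify the bundles for different $s$. A right inverse of norm at most $C\Lambda$ extends continuously to nearby $s$ with norm at most $2C\Lambda$, and a partition of unity patches these extensions. The fixed point in Lemma 1 then depends continuously on $s$.

On $S$ we have $R\asymp N$. So for large $b$, (6) and (12) show that the $1$-jets of $h_s$ and $u_s$ on $S$ differ by $o(N^{-2})$, measured in the fixed metric $g_1$. Brouwer's theorem gives $s$ for which $h=h_s$ has the same $1$-jets on $S$ as $u$.

**The remaining conclusions.** Write $\omega=w$ in case (J) and $\omega=w^2$ in case (R). On $U$, (6) and (12) give $h=G(\theta,\omega)+O(t_1)+o(1)$ as $N\to\infty$. We have $|\omega|\le1$, with equality on $\partial\Sigma$. Also $h\to u$ in $C^1$, for the metric $g_1$, on compact subsets of $\Sigma^\circ$. This proves parts 1–3.

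For part 4, we already know that $h$ is an immersion. Fix a small $t_2>0$ and a large $y_2$, and consider a path from $x_0$ to $\partial\Sigma$. Until it first reaches $\{t=t_2\}$, its $h$-length is at least
$$\operatorname{dist}_u(x_0,\partial\Sigma)-Ct_2-o(1).$$
Later it crosses the strip $0\le y\le y_2$. There $dh=d_\omega G\circ d\omega+o(1)$, and $|d\omega|$ is bounded below in the metric $g_N$. Since $|\omega|$ goes from at most $e^{-y_2}$ to $1$, this part has length at least $(m(G)-o(1))(1-e^{-y_2})$. Adding the two bounds completes the proof of Theorem C. ∎

*Remark.* If $S=\emptyset$, it suffices that $u$ be smooth up to $\partial\Sigma$. Any smooth extension solves the equations to infinite order along $\partial\Sigma$, which is enough for Sections 3 and 4. Theorem A therefore holds for such $u$ as well.

## 6. Small discs

For a pair of vectors $v=(v_1,v_2)$ write $\omega\cdot v=(\operatorname{Re}\omega)v_1+(\operatorname{Im}\omega)v_2$.

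**Lemma 5.** *Let $v$ be a frame at a point $q$ of a fixed compact set. Let $a=(a_1,a_2)$ be a pair of vectors orthogonal to $v$, of bounded length, with $a_2=Ja_1$ in case (J). For all sufficiently small $r>0$ there is an immersed disc $\Gamma$, depending smoothly on $(v,a,r)$, with $\Gamma(0)=q$, $d\Gamma_0(\omega)=r\,\omega\cdot v$, and*
$$\exp_q^{-1}\Gamma(\omega)=r\,\omega\cdot v+r^2\big(\omega^2\cdot a+k_v(\omega)\big)+O(r^3)\quad\text{in }C^2 .$$
*Here $k_v$ is a real homogeneous quadratic polynomial, and all bounds are uniform.*

*Proof.* Pull the structure back to $T_qM$ by $\xi\mapsto\exp_q(r\xi)$. It depends smoothly on $(q,r)$, including at $r=0$, where it is constant.

In case (J) the equation is $f_{\bar\omega}+A_r(f)\overline{f_\omega}=0$, where $A_r(0)=0$ and $A_r=rA'+O(r^2)$ with $A'$ real linear. Let $T_0$ be the Cauchy transform on $2\mathbb D$, normalized by subtracting a holomorphic affine function so that its value and its $\omega$-derivative vanish at $0$. Solve
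$$f=\omega\cdot v+r\,\omega^2\cdot a-T_0\big(A_r(f)\overline{f_\omega}\big)$$
by the implicit function theorem. The expansion follows from $T_0\omega=|\omega|^2$ and $T_0\bar\omega=\bar\omega^2/2$.

In case (R) the rescaled metric is Euclidean up to $O(r^2)$. Solve the minimal graph equation over the span of $v$ in the same way, using the Newton potential minus its affine Taylor polynomial. This gives a graph function $r\,\omega^2\cdot a+O(r^2)$ with zero $1$-jet at the origin. Its induced metric is Euclidean at the origin, and Euclidean up to $O(r^2)$ everywhere. The argument of case (J) gives a conformal reparametrization $\mathrm{id}+O(r^2)$ tangent to the identity at $0$. In this case $k_v=0$. ∎

Suppose that $\tau$ has no critical points on the compact set and that $|d\tau(v_1)|,|d\tau(v_2)|$ are small. Then $d\tau(\omega^2\cdot a)$ ranges over all harmonic homogeneous quadratics as $a$ varies. Also $\Delta(\tau\circ\Gamma)(0)=r^2\mathcal L\tau(v)$. So there is a bounded choice of $a$, smooth in $v$, for which
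$$\tau(\Gamma(\omega))=\tau(q)+r\,d\tau(\omega\cdot v)+\tfrac14r^2|\omega|^2\mathcal L\tau(v)+O(r^3). \tag{13}$$

Call a frame at $u(x)$ *transverse* if its span satisfies the condition in the definition of a transverse family.

**Lemma 6.** *Let $u$ be an immersed curve, $F\subset\partial\Sigma$ a finite union of disjoint closed arcs, $\xi$ a vector field along $u|_F$, and $\eta>0$. There is a smooth field $v$ of transverse frames along $u|_{\partial\Sigma}$ with $|\langle\xi,v_1\rangle|,|\langle\xi,v_2\rangle|<\eta$ on $F$.*

*In case (J), suppose a continuous field of Hermitian forms with at least two positive eigenvalues is given on $F$. Then $v_1$ can be chosen positive for these forms. In case (J) one may also take $F=\partial\Sigma$.*

*Proof.* Let $T_x$ be the tangent plane of $u$ at $x$. Perturb $\xi$ by less than $\eta$ so that its projection to $T_x$ never vanishes on $F$.

In case (R), choose unit vectors $v_1\in T_x\cap\xi^\perp$ and $v_2\perp\xi,v_1$, smoothly over the arcs. In case (J), choose $v_1$ in the complex hyperplane $\{\xi,J\xi\}^\perp$, which meets $T_x$ only at zero. The positive vectors in this hyperplane form a nonempty connected open set, so local sections can be joined, even around a full circle.

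The transverse frames form a smooth bundle over $\partial\Sigma$ with connected fibres. Hence $v$ extends over the complementary arcs. ∎

## 7. Proof of Theorem A

**Proposition 7.** *Let $u$ be an immersed curve, $K\subset\Sigma^\circ$ compact, $S\subset\Sigma^\circ$ finite and $D>0$. Then $u$ can be approximated in $C^0(\Sigma)$ and $C^1(K)$ by immersed curves $h$ that have the same $1$-jets on $S$ and satisfy $\operatorname{dist}_h(x_0,\partial\Sigma)>D$.*

*Proof.* We use Nadirashvili's idea of pushing orthogonally to the displacement already made. Fix a compact neighbourhood $Z$ of $u(\Sigma)$ in $M$. The constants below depend only on $Z$.

Take $r$ small and $k=\lceil r^{-3/2}\rceil$. Choose pairwise disjoint sets $I_1,\dots,I_k$, each consisting of one open arc in every boundary circle. Starting from $u_0=u$, we construct $u_1,\dots,u_k$.

Given $u_{j-1}$, apply Lemma 6 with $F=\partial\Sigma\setminus I_j$ and $\eta=r$, taking for $\xi$ the projection of $u_{j-1}-u\in\mathbb R^d$ to $T_{u_{j-1}}M$. Lemma 5 with $a=0$ gives a transverse family $G$ with $m(G)\ge r/2$. For $x\in\partial\Sigma$ and $|\omega|\le1$,
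$$|G(x,\omega)-u(x)|^2\le|u_{j-1}(x)-u(x)|^2+Cr^2+Cr\,1_{I_j}(x).$$
Apply Theorem C with $\varepsilon=r^2$ to obtain $u_j$. Use a collar that misses $K$ and on which $|u-u\circ\operatorname{pr}|<r^2$.

Each boundary point lies in at most one of the sets $I_j$. So on $\partial\Sigma$,
$$|u_j-u|^2\le Ckr^2+Cr\le Cr^{1/2}.$$
In the collar of step $j$, part 2 of Theorem C then gives $|u_j-u|\le Cr^{1/4}$. Outside that collar, $|u_j-u_{j-1}|<r^2$. Hence $|u_j-u|\le Cr^{1/4}$ on all of $\Sigma$. For small $r$ this shows inductively that every $u_j$ stays in $Z$.

The total change in $C^1(K)$ is at most $kr^2$, which tends to $0$ with $r$. The distance from $x_0$ to the boundary grows by at least $k(r/2-r^2)$, which tends to infinity. Take $h=u_k$. ∎

*Proof of Theorem A.* Let $Y=\Sigma$ if $\dim_{\mathbb R}M\ge5$, and $Y=\partial\Sigma$ otherwise. Proposition 7 and (G1) give immersed curves $u_j$, $j\ge1$, injective on $Y$, with $u_1$ close to $u$, and compact domains $K_j$ exhausting $\Sigma^\circ$, such that
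$$\operatorname{dist}_{u_j}(x_0,\Sigma\setminus K_j)>j,\qquad \|u_{j+1}-u_j\|_{C^0(\Sigma)}+\|u_{j+1}-u_j\|_{C^1(K_j)}<\varepsilon_j .$$
We choose $\varepsilon_j<\varepsilon_{j-1}/2$ after $u_j$ and $K_j$. We take it so small that every map within $2\varepsilon_j$ of $u_j$ in these norms is an immersion on $K_j$, satisfies the same distance inequality, and separates the points of $Y$ at $g_1$-distance at least $1/j$.

The limit $h$ is continuous on $\Sigma$, uniformly close to $u$, and injective on $Y$. On $\Sigma^\circ$ it is a complete $C^1$ immersion. It is $J$-holomorphic, or conformal and weakly harmonic, so it is a smooth curve by elliptic regularity. ∎

## 8. Proof of Theorem B and the Corollary

In this section all modifications preserve the $1$-jets on $S$.

**Lemma 8.** *Let $\tau$ be an exhaustion function that is admissible and has no critical points on $\{a<\tau\le a'\}$. Let $K\subset\Sigma^\circ$ be compact, and let $u$ be an immersed curve with $\tau\circ u>a$ on $\Sigma\setminus\operatorname{int}K$. Then $u$ can be approximated in $C^1(K)$ by immersed curves $h$ with $\tau\circ h>a$ on $\Sigma\setminus\operatorname{int}K$ and $\tau\circ h>a'$ on $\partial\Sigma$.*

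*Proof.* Choose $\eta>0$ so that $\tau\circ u>a+3\eta$ on $\Sigma\setminus\operatorname{int}K$ and the hypotheses on $\tau$ hold on the compact set $Z=\{a+\eta\le\tau\le a'+3\eta\}$. There is $c_1>0$ such that, on $Z$, we have $\mathcal L\tau>c_1$ in case (R), and $\mathcal L\tau-c_1|\cdot|^2$ has at least two positive eigenvalues in case (J).

Take $r$ small, $k=\lceil r^{-5/2}\rceil$, and sets $I_1,\dots,I_k$ as in Proposition 7. Set $u_0=u$ and write $\tau_j=\tau\circ u_j|_{\partial\Sigma}$. At step $j$ make the following choices.

- Choose a finite union $F$ of disjoint closed arcs that contains $\{\tau_{j-1}\le a'+2\eta\}\setminus I_j$ and lies in $\{\tau_{j-1}<a'+3\eta\}$.
- By Lemma 6, choose transverse frames with $|d\tau(v_1)|,|d\tau(v_2)|<r^3$ and $\mathcal L\tau(v)>c_1$ on $F$.
- Choose the second-order parameter of Lemma 5 so that (13) holds on $F$, and extend it smoothly and boundedly to $\partial\Sigma$.
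- Choose a smooth radius $r(x)\in[r^4,r]$, equal to $r$ where $\tau_{j-1}\le a'+\eta$ and to $r^4$ where $\tau_{j-1}\ge a'+2\eta$.

Apply Theorem C to these discs with $\varepsilon=r^4$ and a collar that misses $K$. Call the result $u_j$.

We always have $|\tau_j-\tau_{j-1}|\le Cr(x)$. Outside $I_j$, (13) and the choice of radius give $\tau_j-\tau_{j-1}\ge-Cr^4$. If in addition $\tau_{j-1}\le a'+\eta$, they give $\tau_j-\tau_{j-1}\ge c_1r^2/8$.

At each boundary point the total loss is therefore at most $Cr+Ckr^4=O(r)$. Above the level $a'+2\eta$ the steps have total size $O(kr^4)$. So the boundaries remain in a fixed compact subset of $\{\tau>a+2\eta\}$, and the constants are uniform in $j$. Since $kr^2\to\infty$, every boundary point passes the level $a'+\eta$ and ends above $a'$.

At step $j$, a point of the collar is mapped within $Cr$ of $u_{j-1}(\partial\Sigma)$, and every other point moves by less than $r^4$. Hence $\tau\circ u_k>a$ on $\Sigma\setminus\operatorname{int}K$. The change in $C^1(K)$ is at most $kr^4$, which tends to $0$. Take $h=u_k$. ∎

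After increasing $c$ slightly and perturbing $\varrho$, we may assume that $\varrho$ is a Morse function with distinct critical values and is admissible on $\{\varrho\ge c\}$.

**Lemma 9.** *The conclusion of Lemma 8 holds for $\tau=\varrho$ and all $c\le a<a'$.*

*Proof.* The conclusions for consecutive intervals can be composed, by enlarging $K$ between the steps. So it suffices to cross one critical value. Normalize it to be $0$, with $a<0$ and no critical value in $(a,0)$. Following the idea of [9], we flatten $\varrho$ along its descending disc.

Choose Morse coordinates with $\varrho=|Y|^2-|X|^2$ on a small closed product of balls. We have $\dim Y\ge2$. Otherwise the Hessian would be nonpositive on a real hyperplane. That hyperplane contains a two-plane in case (R) and a complex hyperplane in case (J), contradicting admissibility.

For small $\eta>0$ choose a smooth nondecreasing function $k$ on $[0,\infty)$ with $k(s)=s^2$ for $s\le1$, with $-\eta\le k''\le2$, and equal to a constant $k_\infty$ for large $s$. Let $\chi(|Y|)$ be a nonincreasing cutoff supported in the $Y$-ball and equal to $1$ near $0$. For small $\delta$ define
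$$\tau=\varrho+\beta,\qquad \beta=\delta^2k_\infty-\delta^2\chi(|Y|)\big(k_\infty-k(|X|/\delta)\big),$$
with $\beta=\delta^2k_\infty$ outside the chart. Then $0\le\beta\le\delta^2k_\infty$, and $\tau$ has three properties.

- *It is admissible wherever $\varrho$ is.* Indeed $d\beta=O(\delta)$, and the coordinate Hessian of $\beta$ is at least $-\eta-O(\delta)$. It suffices to choose first $\eta$ and then $\delta$ small.
- *It has no critical points on $\{0<\tau\le a_1\}$, for some $a_1>0$ independent of small $\delta$.* In the chart, $Y\cdot\partial_Y\tau\ge2|Y|^2$, and $\tau\le0$ on $\{Y=0\}$. Outside the chart, $\tau-\varrho$ is a small constant.
- *It is positive on $\{\varrho>-\delta^2\}\setminus\{Y=0\}$.* In the chart, where $|X|\le\delta$, we have $\tau\ge|Y|^2$. Everywhere else $\beta\ge\delta^2$.

Take $\delta$ so small that $\delta^2k_\infty<\min(-a,a_1/2)$. Use Lemma 8 for $\varrho$ to move the boundary into $\{\varrho>-\delta^2\}$. By (G2), make it avoid $\{Y=0\}$. It now lies in $\{\tau>0\}$.

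Enlarge $K$ to $K'$ so that $\tau>0$ on the image of $\Sigma\setminus\operatorname{int}K'$. Use Lemma 8 for $\tau$ to move the boundary into $\{\tau>a_1\}\subset\{\varrho>a_1/2\}$. Outside $K'$ the new curve has $\tau>0$, hence $\varrho>a$. On $K'\setminus\operatorname{int}K$ the inequality $\varrho>a$ persists by approximation. ∎

*Proof of Theorem B.* Let $u_0=u$. Choose a large compact domain $K_0$ with $x_0$ in its interior and $\varrho\circ u>c$ off its interior. Apply Lemma 9 and Proposition 7 alternately. This gives immersed curves $u_j$ and compact domains $K_j$ exhausting $\Sigma^\circ$ such that
$$\varrho\circ u_j>c+j\ \text{ and }\ \varrho\circ u_{j+1}>c+j\ \text{ on }\Sigma\setminus\operatorname{int}K_j,\qquad \operatorname{dist}_{u_j}(x_0,\Sigma\setminus K_j)>j .$$
Moreover, $u_{j+1}$ is as close to $u_j$ in $C^1(K_j)$ as we wish. If the errors decrease fast enough, the limit $h$ is a complete immersed curve, as in the proof of Theorem A. It satisfies $\varrho\circ h>c+j-1$ on $K_{j+1}\setminus K_j$, so it is proper. ∎

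*Proof of the Corollary.* By the Gunning–Narasimhan theorem [13], every open Riemann surface immerses holomorphically in $\mathbb C$. So a neighbourhood of $\Sigma$ immerses holomorphically in $\mathbb D$. Composing with a disc from Lemma 5 gives an immersed curve on $\Sigma$ in any prescribed open set. Part 1 now follows from Theorem A. Part 2 follows from Theorem B, with $\varrho$ the squared distance from a point.

For part 3, start with a small disc having the given centre and direction, and let $S=\{0\}$. Apply Lemma 9 in $\Omega$ to a Morse perturbation of the strictly plurisubharmonic exhaustion $1/(c-\varrho)$. This moves the boundary into a thin neighbourhood of $\partial\Omega$ on whose closure $d\varrho\ne0$.

Put $d(x)=c-\varrho(u(x))$ for $x\in\partial\mathbb D$. Use Lemma 6 with $F=\partial\mathbb D$, $\xi=\nabla\varrho$ and $\eta$ very small. Take discs satisfying (13) with radius $r(x)=c_2\sqrt{d(x)}$, where $c_2$ is a small fixed constant. By (13) these discs lie in $\Omega$, and on their boundaries $c-\varrho\le(1-2\vartheta)d(x)$ for a fixed $\vartheta>0$.

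Theorem C gives a new immersed disc in $\Omega$ for which $\max d$ is reduced by the factor $1-\vartheta$. Its uniform distance from the old disc is at most $C\sqrt{\max d}$. The iterates therefore converge uniformly on $\overline{\mathbb D}$, and the limit maps $\partial\mathbb D$ into $\partial\Omega$. If the errors on an exhausting sequence of compact sets are small enough, the limit immerses $\mathbb D$ into $\Omega$. It is then proper. ∎
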